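\documentclass[a4paper,11pt]{article}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}[thm]{Claim}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{de}[thm]{Definition}

\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cals}{\mathcal{S}}
\newcommand{\call}{\mathcal{L}}

\title{Growth sequences of infinite simple groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We construct a two-generated simple group whose direct square is not two-generated. This settles a problem left open by Wiegold and Wilson in 1978. More generally, we determine all the sequences which occur as $(d(S^k))_{k\ge 1}$ for a finitely generated infinite simple group $S$, where $d$ denotes the minimal number of generators.

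The groups are obtained by small cancellation over $\Aut(\FF_n)$. Their generating tuples are controlled by means of the persistence of long intersections property of Genevois and Horbez.
\end{abstract}

\tableofcontents

\section{Introduction}

\noindent
Given a finitely generated group $G$, let $d(G)$ be its minimal number of generators. The \emph{growth sequence} of $G$ is the sequence $(d(G^k))_{k\ge1}$. For a nonabelian finite simple group, it is governed by a formula of Hall \cite{Hall} and grows logarithmically. Wiegold and Wilson \cite{WW} found that infinite simple groups behave very differently: if $S$ is such a group, then
$$d(S)\le d(S^k)\le d(S)+1\quad\text{for every } k\ge 1.$$
They left open whether the second value is ever attained. Wiegold returned to the first case of this problem in a paper entitled \emph{Is the direct square of every $2$-generator simple group $2$-generator?} \cite{Wie}. To our knowledge, no infinite simple group with a non-constant growth sequence was known.

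\medskip\noindent
By Hall's argument, $S^k$ is $n$-generated if and only if the free group $\FF_n$ has at least $k$ normal subgroups with quotient $S$. Our main result shows that the number of such subgroups can be prescribed.

\begin{thm}\label{thm:main}
Let $n\ge 2$ and $m\in\{1,2,\dots\}\cup\{\infty\}$. There exists an infinite simple group $S$ with $d(S)=n$ such that:
\begin{enumerate}
\item exactly $m$ normal subgroups of $\FF_n$ have quotient isomorphic to $S$, and all of them are characteristic;
\item every proper subgroup of $S$ generated by at most $n$ elements is free.
\end{enumerate}
\end{thm}

\noindent
The case $n=2$, $m=1$ gives a negative answer to Wiegold's question.

\begin{cor}\label{cor:square}
There exists a two-generated simple group $S$ such that $S\times S$ is not two-generated.
\end{cor}

\noindent
The general case shows that, apart from monotonicity, the inequality of Wiegold and Wilson is the only restriction.

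\begin{cor}\label{cor:classification}
A sequence of integers $(d_k)_{k\ge1}$ is the growth sequence of a finitely generated infinite simple group if and only if it is non-decreasing, $d_1\ge 2$, and $d_k\le d_1+1$ for every $k$.
\end{cor}

\noindent
Let us compare these statements with earlier work. If $d(S\times S)>d(S)=n$, then all epimorphisms $\FF_n\to S$ have the same kernel, which is therefore characteristic. This led Wiegold to ask whether $\FF_n$ has an infinite simple characteristic quotient at all \cite[Problem~6.45]{Kou}. Coulon and Fournier-Facio \cite{CFF} constructed such quotients by small cancellation over $\Aut(\FF_n)$, using the acylindrical hyperbolicity of this group proved by Genevois and Horbez \cite{GH}. Theirs is the closest result that we know, and we follow their strategy for making the kernel characteristic. It does not by itself decide the problem on growth sequences, because one characteristic kernel does not exclude the existence of others.

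\medskip\noindent
In another direction, subgroups of small rank are well understood in some quotients of free groups. Guba \cite{Guba} constructed a finitely generated simple group whose two-generated subgroups are free. Arzhantseva and Olshanskii \cite{AO} proved that the subgroups of rank less than $n$ in a generic $n$-generated group are free, by a surgery on Stallings graphs. Kapovich and Schupp \cite{KS} applied this method to generating $n$-tuples. These arguments use relators which are generic words in a fixed basis. A characteristic subgroup contains all the automorphic images of its elements, and these are far from generic. Our task is to carry out the surgery of \cite{AO} in all bases at once.

\medskip\noindent
Our construction uses infinitely many relations. We do not know whether the group in Corollary~\ref{cor:square} can be finitely presented.

\paragraph*{A word on the proof.} Assume that $m=1$. The key idea of \cite{GH} is the \emph{persistence of long intersections}: if a sufficiently filling word occurs in an element of $\FF_n$, then no automorphism can cancel it. We apply this idea to a generic subgroup $K\le\FF_n$ of large rank. It yields a hyperbolic Cayley graph $X$ of $\Aut(\FF_n)$ in which $K$ is hyperbolically embedded. Moreover, $X$ remains closely tied to the Cayley tree of $\FF_n$. Length in $X$ is almost additive along reduced words, and a long letter from $K$ on a geodesic of $X$ corresponds to an actual subword in a suitable basis. We need these two features, which are not provided by acylindrical hyperbolicity alone.

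\medskip\noindent
We then add relators one at a time so as to make the quotient $S$ of $\FF_n$ simple. Each relator contains many distinct long elements of $K$, which we call markers. Given an $n$-tuple in $S$, we choose a lift to $\FF_n$ which generates a subgroup $H$ of minimal volume, where the volume is measured in $X$ and so does not depend on a basis. If $H$ does not embed in $S$, then in some basis almost all the markers of a relator are read along a path in the Stallings graph of $H$. Unless $H=\FF_n$, a definite proportion of these markers lies on one arc, which the path crosses only once. Replacing this arc by the missing part of the relator decreases the volume, a contradiction.

\paragraph*{Organization of the paper.} Section~\ref{sec:prelim} contains background on growth sequences and on small cancellation. In Section~\ref{sec:geometry}, we construct $K$ and $X$, and we pass to a free product of $m$ copies of $\Aut(\FF_n)$. The simple group is defined in Section~\ref{sec:quotient}. Its $n$-generated subgroups are analysed in Section~\ref{sec:tuples}, where Theorem~\ref{thm:main} is proved.

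\section{Preliminaries}\label{sec:prelim}

\subsection{Direct powers of simple groups}

\noindent
Let $S$ be a nonabelian simple group. A homomorphism $(\alpha_1,\dots,\alpha_k):\FF_n\to S^k$ is onto if and only if the $\alpha_i$ are onto and have pairwise distinct kernels \cite{Hall}. Suppose that $S$ is infinite and generated by $s_1,\dots,s_n$. As $s$ varies in $S$, the tuples $(s_1,\dots,s_n,s)$ define epimorphisms $\FF_{n+1}\to S$ with pairwise distinct kernels. This is the reason for the inequality $d(S^k)\le d(S)+1$.

\medskip\noindent
Consequently, the group from Theorem~\ref{thm:main} satisfies $d(S^k)=n$ for $k\le m$ and $d(S^k)=n+1$ for $k>m$. Corollaries~\ref{cor:square} and~\ref{cor:classification} follow.

\subsection{Hyperbolically embedded subgroups}\label{sub:he}

\noindent
Let $G$ be a group, let $(K_j)$ be a family of subgroups, and let $\cals$ be a symmetric set which generates $G$ together with these subgroups. Let $X$ be the Cayley graph of $G$ with respect to the alphabet $\cals\sqcup\bigsqcup_jK_j$. We write $\|p\|$ for the length of a word or of a path, and we often identify a word with a path that it labels. An edge labelled by a letter from $K_j$ is a \emph{$K_j$-edge}; it lies in a left coset of $K_j$. The \emph{relative length} of $k\in K_j$ is the least length of a path from $1$ to $k$ which uses no $K_j$-edge lying in the coset $K_j$.

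\medskip\noindent
Following Dahmani, Guirardel and Osin \cite{DGO}, the family $(K_j)$ is \emph{hyperbolically embedded} in $(G,\cals)$ if $X$ is hyperbolic and each $K_j$ has only finitely many elements of any given finite relative length. We assume this for the rest of the section. The property is preserved when finitely many letters are added to $\cals$ \cite[Corollary~4.27]{DGO}. It implies that $K_j\cap gK_jg^{-1}$ is finite for $g\notin K_j$ \cite[Proposition~4.33]{DGO}.

\medskip\noindent
A path is a \emph{$\lambda$-quasi-geodesic} if each of its subpaths, with endpoints $x,y$, has length at most $\lambda(d_X(x,y)+1)$. It is \emph{without backtracking} if, for every $j$, no two of its $K_j$-edges lie in the same coset. Two paths are \emph{$\kappa$-close} if their initial points are at distance at most $\kappa$, and so are their terminal points. A \emph{$j$-word} is a word which alternates between letters from $K_j$, called its \emph{markers}, and letters from $\cals$ that do not represent elements of $K_j$. The next two lemmas are variations on \cite[Lemma~4.21]{DGO}.

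\begin{lemma}\label{lemma:alternating}
For every $j$, there is a finite set $\Omega\subseteq K_j$ such that every $j$-word with markers outside $\Omega$ is a $4$-quasi-geodesic without backtracking.
\end{lemma}

\begin{proof}
Call a $K_j$-edge of a closed path isolated if no other $K_j$-edge of the path lies in its coset. By \cite[Proposition~4.14]{DGO}, there is $D>0$ such that, in a geodesic polygon with $t$ sides, the labels of the sides that are isolated $K_j$-edges have total relative length at most $Dt$. Let $\Omega$ consist of the elements of relative length at most $10D$, and let $p$ be a word as in the statement.

If two markers of $p$ lie in the same coset, choose an innermost such pair. There are $t\ge1$ markers between them. These are isolated in a polygon with at most $2t+2$ sides, which is impossible. Now join the endpoints of $p$ by a geodesic $p'$. All but at most $\|p'\|$ markers are isolated in the resulting polygon, so
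$$10D\left(\tfrac12(\|p\|-1)-\|p'\|\right)\le D(\|p\|+1).$$
Hence $\|p\|\le4(\|p'\|+1)$. The same applies to subwords of $p$.
\end{proof}

\begin{de}\label{de:copy}
Let $\Omega\subseteq K_j$ and $R\ge0$. An \emph{$(\Omega,R)$-copy in $G$} of a $j$-word $v_1w_1\cdots w_{b-1}v_b$, with markers $v_l$, is a word $k_1z_1\cdots z_{b-1}k_b$ such that:
\begin{itemize}
\item each $k_l$ is a letter from $K_j$, and $k_l=s_lv_ls'_l$ with $s_l,s'_l\in\Omega$;
\item each $z_l$ is a word of length at most $R$ whose letters from $K_j$ belong to $\Omega$, and $s'_lz_ls_{l+1}=w_l$ in $G$.
\end{itemize}
\end{de}

\begin{lemma}\label{lemma:copy}
For every $j$ and $\lambda\ge4$, there are $R\ge0$ and a finite set $\Omega\subseteq K_j$ with the following property. Let $\kappa\ge 0$, let $p$ be a path labelled by a $j$-word with markers outside $\Omega$, and let $p'$ be a $\lambda$-quasi-geodesic without backtracking which is $\kappa$-close to $p$. Then, after removing at most $4\kappa+R$ letters from each end of $p$, the remaining word has an $(\Omega,R)$-copy in $p'$. Moreover, if the edge $k_l$ starts at $g$, then the edge $v_l$ starts at $gs_l$.
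\end{lemma}

\begin{proof}
In this proof, bounded means bounded independently of $p,p',\kappa$. By Lemma~\ref{lemma:alternating}, we may assume that $p$ is a $4$-quasi-geodesic without backtracking. So, away from its ends, $p$ fellow-travels $p'$ in the same direction at some bounded distance $\delta$. Let $v_l$ be a marker in this part of $p$. Take a subpath of $p$ of bounded length, centred at $v_l$, whose endpoints are much further than $\delta$ from $v_l$, and join these endpoints to $p'$ by paths of length at most $\delta$. These two paths miss the coset of $v_l$. We obtain a closed path of bounded length whose $K_j$-edges in this coset are $v_l$ and at most one edge $k_l$ of $p'$. If $v_l$ has large relative length, then $k_l$ must exist, and the initial points of the two edges differ by an element of bounded relative length, as do their terminal points. This gives $s_l$ and $s'_l$.

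The edges $k_l$ and $k_{l+1}$ are at distance at most $3$, so the subpath of $p'$ between them has bounded length. Suppose that $k_{l+1}$ precedes $k_l$. Then the terminal point of $v_l$ is joined to the initial point of $k_l$ by a path of bounded length with no $K_j$-edge in their coset: follow $w_l$, an edge to the initial point of $k_{l+1}$, and then $p'$. This bounds the relative length of $v_l$, which we can exclude. So $k_l$ precedes $k_{l+1}$. The subpath $z_l$ between them satisfies $s'_lz_ls_{l+1}=w_l$. Every $K_j$-edge of $z_l$ is isolated in the corresponding closed path, so it has bounded relative length.
\end{proof}

\subsection{Review of small cancellation}

\noindent
Let $r$ be a word. Its \emph{shifts} are the cyclic permutations of $r$ and of $r^{-1}$. We say that $r$ satisfies $C(\kappa,\mu,\rho)$ if $\|r\|\ge\rho$, if its shifts are $4$-quasi-geodesics, and if the following holds. Whenever two shifts $r_1,r_2$ have prefixes $U_1,U_2$ with $U_2=YU_1Z$ in $G$, where $\|Y\|,\|Z\|\le\kappa$ and $Yr_1Y^{-1}\ne r_2$ in $G$, one has $\|U_1\|,\|U_2\|<\mu\|r\|$.

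\medskip\noindent
The following statement combines \cite[Lemma~4.4]{Osin} with \cite[Lemma~4.4]{Hull}, whose proof keeps the relative generating set unchanged. It extends work of Olshanskii \cite{Ols}.

\begin{thm}[Osin, Hull]\label{thm:sc}
For all $\varepsilon_0>0$ and $R_0\ge1$, there are $\kappa,\mu,\rho>0$ such that the following holds for every word $r$ satisfying $C(\kappa,\mu,\rho)$, with $\bar G=G/\langle\langle r\rangle\rangle$.
\begin{enumerate}
\item The map $G\to\bar G$ is injective on the ball of radius $R_0$ of $X$, and $(K_j)$ is hyperbolically embedded in $(\bar G,\cals)$.
\item Every geodesic of $X$ from $1$ to a nontrivial element of $\langle\langle r\rangle\rangle$ has a subpath which is $\kappa$-close to a path labelled by a subword of a shift of $r$, of length at least $(1-\varepsilon_0)\|r\|$.
\end{enumerate}
\end{thm}

\section{A hyperbolic Cayley graph for $\Aut(\FF_n)$}\label{sec:geometry}

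\noindent
From now on $n\ge2$ is fixed. We write $F=\FF_n$, with basis $x_1,\dots,x_n$ and Cayley tree $T_0$. We identify $F$ with the subgroup of inner automorphisms in $A=\Aut(F)$. The group $A$ acts on $\partial F$, and hence on the set of lines of $T_0$. We denote by $\ell(g)$ the translation length of $g\in F$, and by $T_H$ the minimal subtree of a nontrivial subgroup $H\le F$. The quotient $T_H/H$ is the \emph{core graph} of $H$. Its \emph{natural edges} are the arcs into which it is cut by the vertices of valence at least $3$; a circle has one natural edge. If $H$ has rank $t$, there are at most $3t$ of them.

\subsection{Persistence of long intersections}

\noindent
Let $U$ be the set of cyclically reduced words of length $1$ or $2$. Fix a reduced word $W$ which contains $u^{20n}$ for every $u\in U$. In particular $W$ contains all reduced words of length $2$.

\medskip\noindent
Given $\varphi\in A$, let $\Lambda=\max_{u\in U}\ell(\varphi(u))$, and let $u_\varphi\in U$ realise this maximum. The axes of the elements $\varphi(x_i)$ are pairwise at distance at most $\Lambda/2$. So some point of $T_0$ is within $\Lambda/4$ of all of them, and it is moved at most $2\Lambda$ by each $\varphi(x_i)$. This gives a $2\Lambda$-Lipschitz map $f_\varphi:T_0\to T_0$, linear on edges, such that $f_\varphi(gy)=\varphi(g)f_\varphi(y)$. Put $B_\varphi=4n\Lambda$. By bounded backtracking (\cite[Lemma~3.1]{BFH} or \cite[Lemma~5.3]{GH}), the image of a segment $[y,z]$ lies in the $B_\varphi$-neighbourhood of $[f_\varphi(y),f_\varphi(z)]$. On the other hand,
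\begin{equation}\label{eq:stretch}
d(f_\varphi(y),f_\varphi(z))\ge 5B_\varphi\quad\text{if $[y,z]$ is labelled by }u_\varphi^{20n}.
\end{equation}
The comparison of these two estimates is the mechanism behind \cite[Proposition~5.2]{GH}. We need the following version of that result.

\begin{lemma}\label{lemma:persistence}
Let $l,l'$ be two disjoint lines of $T_0$ whose bridge contains a segment labelled by $W$. Then, for every $\varphi\in A$, the lines $\varphi(l)$ and $\varphi(l')$ are at distance at least $2$.
\end{lemma}

\begin{proof}
Every segment from $l$ to $l'$ contains a subsegment labelled by $u_\varphi^{\pm20n}$. By \eqref{eq:stretch} and bounded backtracking, $f_\varphi(l)$ and $f_\varphi(l')$ are at distance at least $3B_\varphi$. These two sets contain $\varphi(l)$ and $\varphi(l')$.
\end{proof}

\subsection{A generic subgroup}

\noindent
Let $q=3n+1$. The genericity arguments in the next proof come from \cite{AO} and \cite{KSS}.

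\begin{lemma}\label{lemma:generic}
There is a subgroup $K\le F$, with free basis $a_0,\dots,a_q$ and with $1\in T_K$, such that:
\begin{enumerate}
\item every sufficiently long segment of $T_K$ contains a segment labelled by $W$;
\item $K\cap\varphi(K)=\{1\}$ for every $\varphi\in A\setminus K$;
\item a proper subgroup of $F$ of rank $t\le n$ contains conjugates of nontrivial powers of at most $3t$ of the elements $a_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $a_0,\dots,a_q$ be independent uniformly random reduced words of length $2s^2$. Let $\Sigma\le A$ be the finite group of signed permutations of the basis. The following properties hold with probability tending to $1$ as $s\to\infty$.
\begin{itemize}
\item[(R1)] No word of length $s$ occurs twice in the family of words $\sigma(a_i)^{\pm1}$, for $\sigma\in\Sigma$ and $0\le i\le q$.
\item[(R2)] Every subword of length $s$ of $a_i$ contains $W$, and the frequencies in $a_i$ of the reduced words of length $2$ are as close to each other as we wish.
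\item[(R3)] No subword of length $s^2$ of $a_i$ can be read in a subgraph with at most $12ns$ edges of the core graph of a proper subgroup of rank at most $n$.
\end{itemize}
The first two are standard. For (R3), the Euler characteristic shows that such a core graph has at most one vertex of valence $2n$. If it has one, it is a wedge of $n$ loops, one of which has length at least $2$. So a random reduced path leaves the subgraph within any two steps with probability at least $(2n)^{-2}$. There are only $\exp(O(s\log s))$ based labelled graphs to consider, and (R3) follows.

Fix such words, with $s$ large. By (R1) they freely generate a subgroup $K$. Every line of $T_K$ is a concatenation of \emph{blocks}, each obtained from some $a_i^{\pm1}$ by deleting fewer than $s$ letters at each end. Assertion~1 follows from (R2).

By (R2) again, the Whitehead graph of any nontrivial $k\in K$ is a complete graph on $2n$ vertices with nearly equal edge weights. A Whitehead automorphism of the second kind changes $\ell(k)$ by the weight of a cut minus the degree of a vertex. Unless the automorphism is inner, the cut has at least two vertices on each side. As $2(2n-2)>2n-1$, the length then increases. The same holds for $\sigma(k)$ with $\sigma\in\Sigma$. By peak reduction \cite[Section~I.4]{LS}, an automorphism which does not increase $\ell(k)$ therefore lies in $F\rtimes\Sigma$.

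Suppose that $K\cap\varphi(K)\ne\{1\}$. The previous paragraph applies to $\varphi$ or to $\varphi^{-1}$, so $\varphi=g\sigma$ with $g\in F$ and $\sigma\in\Sigma$. A line in $T_K\cap gT_{\sigma(K)}$ has two decompositions into blocks, and some block of the first overlaps a block of the second in at least $s$ letters. By (R1), we have $\sigma=1$, and the two blocks come from the same copy of a word $a_i$. The initial vertex of this copy lies in both $K$ and $gK$. So $\varphi\in K$, which proves Assertion~2.

Let $H$ be a proper subgroup of rank $t\le n$. If $H$ contains a conjugate of a nontrivial power of $a_i$, then by (R3) the corresponding loop in the core graph crosses a natural edge of length at least $4s$. If the loops of $a_i$ and $a_{i'}$ cross the same such edge, then $a_i^{\pm1}$ and $a_{i'}^{\pm1}$ share a subword of length $s$, so $i=i'$. This proves Assertion~3. Finally, we conjugate $K$ so that $1\in T_K$.
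\end{proof}

\begin{lemma}\label{lemma:overlap}
There is $\theta\ge 1$ such that every segment of $T_K$ of length at least $\theta$ contains a segment labelled by $W$, and $T_K\cap T_{\varphi(K)}$ has diameter at most $\theta$ for every $\varphi\in A\setminus K$.
\end{lemma}

\begin{proof}
Let $I$ be a segment of $T_K\cap T_{\varphi(K)}$, and let $\psi=\varphi^{-1}$. As $I$ lies on a line of $T_{\varphi(K)}$, the set $f_\psi(I)$ lies in the $B_\psi$-neighbourhood of $T_K$. Let $I_0=[1,u_\psi^{20n}]$, and let $y$ be the midpoint between the $f_\psi$-images of the endpoints of $I_0$. If $g\in F$ satisfies $gI_0\subseteq I$, then $g\in T_K$, and $\psi(g)y\in T_K$ by \eqref{eq:stretch}.

Let $V$ be the number of cells of $T_K/K$. There are at most $V^2$ possibilities for the pair of cosets $(Kg,K\psi(g))$. If $g$ and $g'$ give the same pair, then $g'g^{-1}\in K\cap\varphi(K)$, so $g=g'$. Thus $I$ contains at most $V^2$ translates of $I_0$. By Lemma~\ref{lemma:generic}(1), its length is bounded independently of $\varphi$.
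\end{proof}

\subsection{Construction of the graph}

\begin{prop}\label{prop:one-copy}
There are a symmetric set $\cals_0\subseteq A$ containing $x_1,\dots,x_n$, an $F$-equivariant map $o:A\to F$ which is the identity on $F$, and $C\ge0$, such that the Cayley graph $X_0$ of $A$ with respect to $\cals_0\sqcup K$ has the following properties.
\begin{enumerate}
\item The subgroup $K$ is hyperbolically embedded in $(A,\cals_0)$, and $d_{X_0}(\varphi,o(\varphi))\le1$ for every $\varphi\in A$.
\item For all $a,b\in F$, each vertex of the segment $[a,b]\subseteq T_0$ is within $C$ of every geodesic of $X_0$ from $a$ to $b$.
\item If $\varphi,\psi$ are joined by an edge of $X_0$ which is not a $K$-edge in the coset $K$, then $[o(\varphi),o(\psi)]\cap T_K$ has length at most $C$.
\end{enumerate}
\end{prop}

\begin{proof}
A triple $\tau$ of distinct points of $\partial F$ has a centre $c(\tau)\in F$. Fix a triple $\tau_0$ with centre $1$ and with two points in $\partial K$. Set $o(\varphi)=c(\varphi\tau_0)$, so that $o(\varphi K)\subseteq T_{\varphi(K)}$. For triples $\tau,\tau'$ and for a line $l$, let
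$$D(\tau,\tau')=\sup_{\varphi\in A}\mathrm{length}\big([c(\varphi\tau),c(\varphi\tau')]\cap T_K\big),\qquad D(l)=\sup_{\varphi\in A}\mathrm{length}\big(\varphi(l)\cap T_K\big).$$
The first length is the distance between the projections of the two centres to $T_K$. So $D$ is $A$-invariant and satisfies the triangle inequality. Inside $D$, we write $\varphi$ for $\varphi\tau_0$.

\begin{claim}\label{claim:lipschitz}
If $d(c(\tau),c(\tau'))\le1$, then $D(\tau,\tau')\le\theta$. In particular $D(\varphi,o(\varphi))\le\theta$.
\end{claim}

\noindent
Otherwise some segment $[c(\varphi\tau),c(\varphi\tau')]$ contains a segment labelled by $W$. It is the bridge between a line joining two points of $\varphi\tau$ and a line joining two points of $\varphi\tau'$. The images of these lines under $\varphi^{-1}$ pass through $c(\tau)$ and $c(\tau')$. This contradicts Lemma~\ref{lemma:persistence}.

\begin{claim}\label{claim:line}
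Any two vertices $a,b\in F$ lie on a line $l$ with $D(l)\le D(a,b)+4\theta$.
\end{claim}

\noindent
By Whitehead's lemma \cite{Sta}, the Whitehead graph of a primitive element is disconnected or has a cut vertex. So its axis does not contain $W$, and therefore axes of primitive elements satisfy $D\le\theta$. We may assume that $a\ne b$. Choose such axes $l_a,l_b$ through $a,b$, and a line $l\supseteq[a,b]$ joining an end of $l_a$ to an end of $l_b$. Let $\tau_a$ be a triple with centre $a$ containing both ends of $l_a$, and define $\tau_b$ likewise. Then $D(\tau_a,\tau_b)\le D(a,b)+2\theta$. The claim follows, because $\varphi(l)\subseteq\varphi(l_a)\cup[c(\varphi\tau_a),c(\varphi\tau_b)]\cup\varphi(l_b)$ for every $\varphi$.

\begin{claim}\label{claim:coset}
There is $\theta_1\ge2\theta$ such that, for every $\varphi\in A$ and every vertex $a$ of $T_{\varphi(K)}$, some $k\in K$ satisfies $D(a,\varphi k)\le\theta_1$.
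\end{claim}

\noindent
Take a triple $\tau$ with centre $a$ and with two points in $\varphi(\partial K)$. The centre of $\varphi^{-1}\tau$ lies in $T_K$, so it is at bounded distance from some $k\in K$. Claim~\ref{claim:lipschitz} bounds both $D(a,\tau)$ and $D(\tau,\varphi k)=D(\varphi^{-1}\tau,k)$.

\medskip\noindent
Let $\call$ be the $A$-invariant set of lines with $D(l)\le\theta_1+6\theta$. By Claims~\ref{claim:lipschitz} and~\ref{claim:line},
\begin{equation}\label{eq:common-line}
\text{if } D(\varphi,\psi)\le\theta_1,\text{ then $o(\varphi)$ and $o(\psi)$ lie on a common line of }\call.
\end{equation}
Let $\cals_0$ consist of the elements of $o^{-1}(1)$, their inverses, and the elements $a\in F$ such that $1$ and $a$ lie on a common line of $\call$. Then $d_{X_0}(\varphi,o(\varphi))\le1$. Let $\widehat T$ be obtained from $T_0$ by joining two vertices by an edge whenever they lie on a common line of $\call$ or in a common subtree $T_{\varphi(K)}$. The segment of $T_0$ between two adjacent vertices of $\widehat T$ has diameter at most $1$ in $\widehat T$. By a criterion of Kapovich and Rafi \cite[Corollary~2.4]{KR}, this implies that $\widehat T$ is hyperbolic and that segments of $T_0$ are uniformly Hausdorff-close to geodesics of $\widehat T$.

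The inclusion $\widehat T\to X_0$ is Lipschitz on vertices, by Claim~\ref{claim:coset} and \eqref{eq:common-line}. Let us check that $o:X_0\to\widehat T$ is Lipschitz too. Consider an edge from $\varphi$ to $\varphi s$. If $s\in K$, both images lie in $T_{\varphi(K)}$. If $o(s)=1$ or $o(s^{-1})=1$, then $D(\varphi,\varphi s)\le\theta$ and \eqref{eq:common-line} applies. Otherwise $1$ and $s$ lie on a line $l\in\call$. Choose triples $\tau,\tau'$ with centres $1,s$ containing the ends of $l$. The centres of $\varphi\tau$ and $\varphi\tau'$ lie on $\varphi(l)\in\call$, and they are at $D$-distance at most $2\theta$ from $\varphi$ and $\varphi s$ respectively. So $o(\varphi)$ and $o(\varphi s)$ are at distance at most $3$ in $\widehat T$.

Thus $\widehat T\to X_0$ is a quasi-isometry. It follows that $X_0$ is hyperbolic and that Assertion~2 holds. Assertion~3 holds for $K$-edges by Lemma~\ref{lemma:overlap}, and for the other edges because $D(1,s)\le\theta_1+8\theta$ for $s\in\cals_0$. Finally, Assertion~3 shows that an element of $K$ of relative length $R$ has length at most $CR$ in $F$. So $K$ is hyperbolically embedded.
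\end{proof}

\subsection{The case of several copies}

\noindent
Fix $m$ as in Theorem~\ref{thm:main}. From now on $j$ ranges over the positive integers which are at most $m$. Let $A_j$ be a copy of $A$, and let $F_j$, $K_j$, $\cals_j$, $a_i^{(j)}$, $x^{(j)}$ be the corresponding copies of $F$, $K$, $\cals_0$, $a_i$, $x_1$. Notice that $x^{(j)}\in\cals_j\setminus K_j$. Set
$$\Gamma=\mathop{\ast}_jA_j,\qquad P=\ker\Big(\Gamma\to\mathop{\ast}_jA_j/F_j\Big),\qquad\cals=\bigcup_j\cals_j.$$
Let $X$ be the Cayley graph of $\Gamma$ with respect to $\cals\sqcup\bigsqcup_jK_j$, and write $|\gamma|_X=d_X(1,\gamma)$. The simple group will be a quotient of $P$. When $m=1$, we have $\Gamma=A$ and $P=F$, and one can take $T=T_0$ in the next statement.

\begin{prop}\label{prop:setting}
The family $(K_j)$ is hyperbolically embedded in $(\Gamma,\cals)$. Moreover, there are a simplicial tree $T$ on which $P$ acts freely, $P$-equivariant maps $o:\Gamma\to V(T)$ and $\iota:V(T)\to\Gamma$, and $C\ge0$, with the following properties, where $T_j$ denotes the minimal subtree of $K_j$.
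\begin{enumerate}
\item \textbf{Alignment:} One has $d_X(\gamma,\iota(o(\gamma)))\le C$ for all $\gamma\in\Gamma$. If $y$ is a vertex of a segment $[y',y'']\subseteq T$, then $\iota(y)$ is within $C$ of every geodesic from $\iota(y')$ to $\iota(y'')$.
\item \textbf{Short intersections:} Let $g\in P$. If $\gamma,\gamma'$ are joined by an edge of $X$ which is not a $K_j$-edge in $gK_j$, then $[o(\gamma),o(\gamma')]\cap gT_j$ has length at most $C$. If $g\notin K_j$, then $T_j\cap gT_j$ has diameter at most $C$.
\item \textbf{Missing generator:} Let $H\le P$ have rank at most $n$, and assume that it is not conjugate in $\Gamma$ to any $F_{j'}$. Then, for every $j$, there is $i\in\{1,\dots,q\}$ such that $H$ contains no $P$-conjugate of a nontrivial power of $a_i^{(j)}$.
\end{enumerate}
\end{prop}

\begin{proof}
The graph $X$ is a tree of copies of $X_0$ glued at cut vertices, which gives the first assertion.

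Consider the Bass--Serre tree whose vertices are the elements of $\Gamma$ and the left cosets of the $A_j$, each element being joined to the cosets that contain it. We blow up each coset into a copy of $T_0$, as follows. Choose representatives $tA_j$ of the $P$-orbits of cosets, with $t=1$ for the orbit of $A_j$. The stabiliser of $tA_j$ in $P$ is $tF_jt^{-1}$, and it acts on $T_0$ through $tgt^{-1}\mapsto g$. Replace the vertex $tA_j$ by $T_0$, and attach the edge coming from $t\varphi$ at the vertex $o(\varphi)$ given by Proposition~\ref{prop:one-copy}. For a vertex $g$ of this copy of $T_0$, set $\iota(g)=tg$. Extend the construction $P$-equivariantly. Finally, let $o(\gamma)$ be the vertex $\gamma$ of the resulting tree $T$, and let $\iota(\gamma)=\gamma$.

If a segment $[y',y'']$ passes through a vertex $\gamma\in\Gamma$, then every path of $X$ from $\iota(y')$ to $\iota(y'')$ passes through $\gamma$. So Properties~1 and~2 can be checked in a single coset, where they follow from Proposition~\ref{prop:one-copy} and Lemma~\ref{lemma:overlap}.

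Let $H$ be as in Property~3. By the Kurosh theorem, the subgroups $H\cap gF_jg^{-1}$, for $g$ in a set of representatives of $H\backslash P/F_j$, are free factors of $H$ whose ranks add up to at most $n$. None of them is equal to $gF_jg^{-1}$, since it would then be equal to $H$. By Lemma~\ref{lemma:generic}(3), $H$ contains $P$-conjugates of nontrivial powers of at most $3n<q$ of the elements $a_i^{(j)}$.
\end{proof}

\section{The simple quotient}\label{sec:quotient}

\subsection{The relators}\label{sub:relators}

\noindent
We construct normal subgroups $\{1\}=N_0\le N_1\le\cdots$ of $\Gamma$, contained in $P$, and we write $\Gamma_i=\Gamma/N_i$. At each step we add at most one relator $r_i$, and finitely many letters to $\cals$. We denote by $X_i$ the Cayley graph of $\Gamma_i$ with respect to the alphabet obtained after step $i$ (for $i\ge1$; the initial graph is $X$). We also define \emph{occurrences} of $r_i$, which are certain words. A word is \emph{$i$-reduced} if it is geodesic in $X$ and none of its subwords is an occurrence of one of $r_1,\dots,r_i$. We maintain the following two properties, which hold for $i=0$.
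\begin{itemize}
\item[(P1)] The family $(K_j)$ embeds in $\Gamma_i$, and it is hyperbolically embedded with respect to the current alphabet.
\item[(P2)] There is $\lambda_i$ such that all $i$-reduced words are $\lambda_i$-quasi-geodesics without backtracking in the Cayley graph of $\Gamma_i$.
\end{itemize}

\noindent
Enumerate the triples $(j,w,z)$ with $w,z\in P$, so that each appears infinitely often. Let $(j,w,z)$ be the $i$-th triple. If $w$ or $z$ belongs to $K_jN_{i-1}$, we do nothing at step $i$. Otherwise, we add the letters $w^{\pm1},z^{\pm1}$ to the alphabet, and we denote by $X'$ the resulting Cayley graph of $\Gamma_{i-1}$. We then make the following choices, in this order.
\begin{enumerate}
\item Let $\lambda\ge4$ be such that $(i-1)$-reduced words are $\lambda$-quasi-geodesics in $X'$. Let $\Omega,R$ be given by Lemma~\ref{lemma:copy} for $X'$, $j$ and $\lambda$.
\item Let $\varepsilon=\big(100n(1+|w|_X+|z|_X)\big)^{-1}$.
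\item Let $\kappa,\mu,\rho$ be given by Theorem~\ref{thm:sc} for $X'$, with $\varepsilon_0=\varepsilon/40$ and with $R_0\ge 1$ larger than the lengths of all previous relators.
\item Let $L$ be an integer which is large with respect to all the above data, including the constants which depend only on $j$ and on the objects of Proposition~\ref{prop:setting}.
\item Let $e$ be an integer which is large with respect to all the above data, including $L$.
\end{enumerate}
The finitely many lower bounds required of $L$ and $e$ appear in the proofs below. Writing $a_t$ for $a_t^{(j)}$, we set
$$u_l=a_0^{l}a_1^{le}a_2^{le}\cdots a_q^{le}\quad(1\le l\le L),\qquad u_0=u_L,\qquad v_l=u_{l-1}^{-1}u_l.$$
We regard each $v_l$ as a single letter from $K_j$, and we define the $j$-word
$$r_i=v_1\,w\,v_2\,w\cdots v_{L-1}\,w\,v_L\,z.$$
It has length $2L$. Let $N_i$ be the normal closure of $N_{i-1}$ and $r_i$ in $\Gamma$.

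\medskip\noindent
Every shift of $r_i$ which starts with a marker can be written, after renumbering, as $v_1w_1\cdots v_Lw_L$, with $w_l\in\{w^{\pm1},z^{\pm1}\}$ and
\begin{equation}\label{eq:marker}
v_l=a_q^{-e_{l-1}}\cdots a_1^{-e_{l-1}}\,a_0^{c_l}\,a_1^{e_l}\cdots a_q^{e_l}.
\end{equation}
Here $0<|c_l|<L$, the numbers $e_0,\dots,e_{L-1}$ are distinct positive multiples of $e$, and $e_L=e_0$. Let $b=\lceil(1-\varepsilon)L\rceil$, so that $b<L$.

\begin{de}
An \emph{occurrence} of $r_i$ is an $(\Omega,R)$-copy in $\Gamma_{i-1}$ of the prefix $v_1w_1\cdots v_b$ of such a shift.
\end{de}

\begin{lemma}\label{lemma:sc}
The word $r_i$ satisfies $C(\kappa,\mu,\rho)$ in $X'$. Consequently (P1) holds at step $i$.
\end{lemma}

\begin{proof}
As $e$ is large, the shifts of $r_i$ are $4$-quasi-geodesics without backtracking, by Lemma~\ref{lemma:alternating}. Consider $\kappa$-close paths labelled by prefixes of two shifts, one of them of length at least $2\mu L$. As $L$ is large, Lemma~\ref{lemma:copy} provides a marker $v$ of this path and a marker $v'$ of the other with $v'=svs'$, where $s,s'\in\Omega$. Compare the expressions \eqref{eq:marker} in the free group $K_j$, bearing in mind that $e$ is much larger than the lengths of $s$ and $s'$. The powers of $a_0$ must be aligned, and the adjacent exponents of $a_1$ must agree. These exponents determine a marker of $r_i^{\pm1}$ together with its position. So $v=v'$ and $s=s'=1$. The two paths therefore share an edge, which occupies the same position in $r_i^{\pm1}$ for both. Their periodic extensions coincide, which gives the equality $Yr_1Y^{-1}=r_2$ in the notation of the small cancellation condition.
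\end{proof}

\subsection{Reduced words}

\begin{lemma}\label{lemma:reduced}
Let $\lambda_i=40\lambda/\varepsilon$. If an $i$-reduced word $p$ is equal in $\Gamma_i$ to a word $p^*$, then $\|p\|\le\lambda_i(\|p^*\|+1)$. If in addition $\|p^*\|\le1$, then $p=p^*$ in $\Gamma_{i-1}$. Consequently (P2) holds at step $i$.
\end{lemma}

\begin{proof}
We argue by induction on $\|p^*\|$, and we may assume that $p^*$ is geodesic in $X_i$, hence in $X'$. Draw $p$ in $X'$ from $1$ to a vertex $g$, and draw $p^*$ from a vertex $h$ to $g$. Then $h\in N_i/N_{i-1}$. If $h=1$ there is nothing to prove, so assume that $h\ne1$. Write $r=r_i$. By Theorem~\ref{thm:sc}, a subpath $[h_-,h_+]$ of a geodesic $[1,h]$ is $\kappa$-close to a path $\omega$, labelled by a subword of a shift of $r$, with $\|\omega\|\ge(1-\varepsilon/40)\|r\|$. Below, \emph{close} means $\kappa'$-close, for a constant $\kappa'$ which depends only on $X'$, $\lambda$ and $\kappa$. Thus $\kappa'$ is negligible compared with $\varepsilon\|r\|$.

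A subpath $\omega'$ of $\omega$ which is close to a subpath of $p^{\pm1}$ has length less than $(1-\varepsilon/2)\|r\|$. Otherwise Lemma~\ref{lemma:copy}, which applies by (P2) at step $i-1$, would give an occurrence of $r$ in $p$. The same bound holds if $\omega'$ is close to a subpath of $(p^*)^{\pm1}$. Indeed, the length of that subpath is at least $\|\omega'\|/4-1-2\kappa'$, and it is at most $\|r\|-\|\omega'\|+2\kappa'$ because $p^*$ is geodesic in $X_i$.

By hyperbolicity, there is a point $h_0\in[1,h]$ such that $[1,h_0]$ fellow-travels $p$ and $[h,h_0]$ fellow-travels an initial segment of $p^*$. The previous paragraph shows that $h_0\in[h_-,h_+]$. Cut $\omega$ at a vertex close to $h_0$, as $\omega=\omega_1\omega_2$. Then $\omega_1$ is close to a subpath of $p^{\pm1}$, so
$$\|\omega_2\|\ge(\varepsilon/2-\varepsilon/40)\|r\|\ge\tfrac25\varepsilon\|r\|.$$
Choose a vertex $y\in p$ close to the initial point of $\omega$. Choose vertices $y_1,y_2\in p^*$ close to the initial and terminal points of $\omega_2$, with $y_2$ between $h$ and $y_1$. Then $d(y_1,y_2)\ge\varepsilon\|r\|/10-1-2\kappa'>1$. This proves the second assertion.

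Let $\bar p$ be the prefix of $p$ ending at $y$. In $\Gamma_i$ it is equal to the word $\bar p^*$ obtained by following $p^*$ from $h$ to $y_2$, going to the end of $\omega$, reading the rest of the relator, and going to $y$. We have
$$\|p^*\|-\|\bar p^*\|\ge d(y_2,g)-2\kappa'-\tfrac{\varepsilon}{40}\|r\|\ge d(y_1,g)+\tfrac{\varepsilon}{20}\|r\|,$$
whereas
$$\|p\|-\|\bar p\|\le\lambda(d(y,g)+1)\le\lambda\big(d(y_1,g)+2\|r\|\big).$$
The first assertion follows from the induction hypothesis applied to $\bar p$ and $\bar p^*$.

Subwords of $p$ are $i$-reduced, so $p$ is a $\lambda_i$-quasi-geodesic in $X_i$. By the second assertion, a subword which represents an element of some $K_{j'}$ in $\Gamma_i$ already does so in $\Gamma_{i-1}$. So $p$ remains without backtracking.
\end{proof}

\noindent
This completes the induction. We set $N=\bigcup_iN_i$ and $S=P/N$. Applying Lemma~\ref{lemma:reduced} with $p^*$ empty, at each step, we obtain the following.

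\begin{cor}\label{cor:greendlinger}
Every geodesic word of $X$ which represents a nontrivial element of $N$ contains an occurrence of some relator $r_i$.
\end{cor}

\subsection{Simplicity}

\noindent
Let $M_j\le F$ be the subgroup which corresponds to $N\cap F_j$.

\begin{prop}\label{prop:simple}
The group $S$ is infinite and simple, and each $F_j$ surjects onto $S$. The subgroups $M_j$ are characteristic in $F$ and pairwise distinct.
\end{prop}

\begin{proof}
Each quotient map is injective on the ball of radius $1$. So $K_j$ embeds in $S$, and $x^{(j)}\notin K_jN$. For all $w,z\in P\setminus K_jN$, a relation $v_1w\cdots v_{L-1}wv_Lz=1$ holds in $S$, with $v_l\in K_j$. Taking $w=x^{(j)}$ shows that $F_j$ surjects onto $S$.

As $v_1\cdots v_L=1$, the same relations show that the normal closure of any $w\in S\setminus K_j$ contains $S\setminus K_j$, and so is equal to $S$. Every nontrivial $k\in K_j$ has a conjugate outside $K_j$ in $S$, namely its conjugate by $x^{(j)}$. Otherwise $K_j$ would have infinite intersection with its conjugate by $x^{(j)}$ in some $\Gamma_i$, contradicting (P1). So $S$ is simple.

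The subgroup $N\cap F_j$ is normal in $A_j$, so $M_j$ is characteristic. Let $j'\ne j$, and consider a step $i\ge j'$ whose triple is $(j,x^{(j)},x^{(j)})$. Then $r_i\in N\cap F_j$. Let $r'$ be the corresponding $j'$-word, which represents the copy of $r_i$ in $F_{j'}$. We require $e$ to be so large that Lemma~\ref{lemma:alternating} applies to $r'$ in $X'$, for each of the finitely many $j'\le i$. Then $r'$ is a $4$-quasi-geodesic without backtracking, so it is nontrivial in $\Gamma_{i-1}$. If it were trivial in $\Gamma_i$, Theorem~\ref{thm:sc}(2) and Lemma~\ref{lemma:copy} would show that it contains a letter from $K_j$, which it does not. By the choice of $R_0$, it remains nontrivial at all later steps. Hence $M_j\ne M_{j'}$.
\end{proof}

\section{Generating tuples}\label{sec:tuples}

\subsection{Volume of a subgroup}

\noindent
A \emph{labelled graph} is a finite connected graph whose oriented edges are labelled by elements of $\Gamma$, opposite edges having inverse labels. The labels define a homomorphism from its fundamental group to $\Gamma$. The graph \emph{carries} a subgroup $H$ if the image of this homomorphism is conjugate to $H$ in $\Gamma$. Its \emph{cost} is the sum, over its unoriented edges, of the lengths $|\cdot|_X$ of the labels.

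\begin{de}
Let $H\le P$ have rank at most $n$. Its \emph{volume} $\vol(H)$ is the least cost of a labelled graph with at most $4n$ edges which carries $H$.
\end{de}

\noindent
The volume is a non-negative integer, and it is invariant under conjugation in $\Gamma$. We now check that it can be computed in $T$ up to a bounded error. Let $Y\subseteq T$ be the convex hull of an $H$-orbit of vertices, with $H\ne\{1\}$. Mark this orbit, the branch points of $Y$, and at most two further orbits of vertices. The marked vertices cut $Y$ into \emph{arcs}. Let $\Theta$ be the graph $Y/H$ whose edges are the orbits of arcs. It has at most $2n-1$ branch points, so it has at most $2n+2$ vertices and at most $4n$ edges. Label the orbit of an arc $[y,y']$ by $\iota(y)^{-1}\iota(y')$. Then $\Theta$ carries $H$.

\begin{lemma}\label{lemma:volume}
There is a constant $C_1$ with the following property. For every nontrivial $H\le P$ of rank at most $n$, there is $\gamma_0\in\Gamma$ such that, for every $\gamma\in\Gamma$, every graph $\Theta$ obtained as above from the $\gamma H\gamma^{-1}$-orbit of $o(\gamma\gamma_0)$ has cost at most $\vol(H)+C_1$.
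\end{lemma}

\begin{proof}
Let $\Delta$ realise $\vol(H)$. Its labels define a map from the vertices of its universal cover to $\Gamma$, equivariant with respect to an epimorphism $\pi_1(\Delta)\to H$. Let $\gamma_0$ be a point of the image. Translating by $\gamma$, we may assume that $\gamma=1$. Each edge of the universal cover, with endpoints sent to $\gamma',\gamma''$, determines a segment $[o(\gamma'),o(\gamma'')]$ of $T$. The union of these segments is connected, $H$-invariant and contains $o(\gamma_0)$. So it contains $Y$.

Subdivide the arcs of $Y$ at the projections to $Y$ of the endpoints of these segments. This does not decrease the cost of $\Theta$, and leaves at most $9n$ orbits of arcs. Each new arc is contained in one of the segments. Fix one segment for each edge of $\Delta$. Every orbit of arcs has a representative in one of these fixed segments, and the representatives have disjoint interiors. By alignment, cutting a segment $[y',y'']$ at a vertex $y$ increases $d_X(\iota(y'),\iota(y''))$ to $d_X(\iota(y'),\iota(y))+d_X(\iota(y),\iota(y''))$ with a bounded additive error. We make a bounded number of cuts, and the lemma follows.
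\end{proof}

\noindent
We also need to transfer long letters from $X$ to $T$.

\begin{lemma}\label{lemma:bgi}
For every $j$, there is a constant $C_2$ such that the following holds for all $g\in P$. If a geodesic of $X$ from $\gamma$ to $\gamma'$ has no $K_j$-edge in $gK_j$, then the projections of $o(\gamma)$ and $o(\gamma')$ to $gT_j$ are at distance at most $C_2$.
\end{lemma}

\begin{proof}
As $T_j/K_j$ is finite, $\iota$ sends the vertices of $gT_j$ into a bounded neighbourhood of $gK_j$, which has diameter $1$ in $X$. By alignment, if a geodesic from $\gamma_1$ to $\gamma_2$ stays far enough from $gK_j$, then $[o(\gamma_1),o(\gamma_2)]$ misses $gT_j$, so its endpoints have the same projection. Our geodesic consists of at most two such pieces and a boundedly long piece. The short intersections property applies to each edge of the latter.
\end{proof}

\subsection{Surgery}

\begin{prop}\label{prop:surgery}
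Let $H\le P$ be a subgroup of rank at most $n$ which is not conjugate in $\Gamma$ to any $F_j$. If $H\cap N\ne\{1\}$, then there is a homomorphism $\beta:H\to P$ with $\beta(h)\in hN$ for all $h\in H$, such that $\vol(\beta(H))<\vol(H)$.
\end{prop}

\begin{proof}
Let $h\in H\cap N$ be nontrivial, let $\gamma_0$ be given by Lemma~\ref{lemma:volume}, and let $p$ be a geodesic of $X$ from $\gamma_0$ to $h\gamma_0$. By Corollary~\ref{cor:greendlinger}, $p$ contains an occurrence $k_1z_1\cdots k_b$ of some relator $r_i$. We use the notation of Section~\ref{sub:relators} for step $i$, and that of Definition~\ref{de:copy}. The statement is invariant under conjugation in $\Gamma$. So we may translate $p$, and conjugate $H$ accordingly, so that the occurrence starts at $1$.

Let $g_l$ be the initial vertex of the edge $k_l$. As $s'_lz_ls_{l+1}\in w_lN$, all the $g_l$ belong to $P$, and
\begin{equation}\label{eq:congruence}
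g_bs_bv_b\in g_1s_1\cdot v_1w_1\cdots w_{b-1}v_b\cdot N.
\end{equation}
We use two kinds of constants. We write $O(1)$ for a quantity which is bounded in terms of the data chosen before $e$, and is thus negligible compared with $e$. We write $C_3,C_4,C_5$ for constants which depend only on $j$ and on the objects of Proposition~\ref{prop:setting}, and are thus negligible compared with $L$.

\medskip\noindent
\textbf{The markers in the tree.} Let $J=[o(\gamma_0),ho(\gamma_0)]$, and let $y_0$ be the projection of $o(1)$ to $T_j$. The edge $k_l$ is the only $K_j$-edge of $p$ in $g_lK_j$. Apply Lemma~\ref{lemma:bgi} to the parts of $p$ before and after it. We find that $J_l=J\cap g_lT_j$ is a segment whose initial and terminal points are within $O(1)$ of $g_ls_ly_0$ and $g_ls_lv_ly_0$.

The segment joining the terminal point of $J_l$ to the initial point of $J_{l+1}$ is within $O(1)$ of $[o(g_lk_l),o(g_{l+1})]$. The word $z_l$ has length at most $R$, and its letters from $K_j$ belong to $\Omega$. So, by the short intersections property, this segment meets every $P$-translate of $T_j$ in length $O(1)$. In particular $J_1,\dots,J_b$ appear in this order along $J$, with overlaps $O(1)$. Let $I=[y_-,y_+]$ be the oriented segment from the initial point of $J_1$ to the terminal point of $J_b$.

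By the missing generator property, there is $a\in\{a_1,\dots,a_q\}$ such that $H$ contains no $P$-conjugate of a nontrivial power of $a$. Let $\ell$ be the translation length of $a$ in $T$. By an \emph{axis} we now mean the oriented axis of a $P$-conjugate of $a$. A \emph{run} is a segment of length at least $e/2$ which is the intersection of $I$ with an axis. It is \emph{positive} or \emph{negative} according to whether the two orientations agree or not.

The axis of $gag^{-1}$ lies in $gT_j$. If $gK_j$ is none of the cosets $g_lK_j$, this axis meets each $J_l$ and each gap between them in length $O(1)$, so it does not give a run. The other runs can be read from \eqref{eq:marker}, since the orbit map $K_j\to T_j$ is a quasi-isometry. We conclude that the runs are exactly:
\begin{itemize}
\item one positive run $I_l^+\subseteq J_l$, of length $e_l\ell+O(1)$, for each $1\le l\le b$;
\item one negative run $I_l^-\subseteq J_l$, of length $e_{l-1}\ell+O(1)$, for each $1\le l\le b$.
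\end{itemize}
As $b<L$, the numbers $e_0,\dots,e_b$ are distinct multiples of $e$. So the positive runs have pairwise distinct lengths, and the only negative run which can have the same length as $I_l^+$ is $I_{l+1}^-$.

\medskip\noindent
\textbf{An arc which is crossed once.} Let $Y$ be the convex hull of $H\cdot o(\gamma_0)$. It contains $I$. Define arcs and the labelled graph $\Theta$ as before, marking in addition the orbits of $y_-$ and $y_+$. There are at most $3n$ orbits of marked vertices, and $I$ is a concatenation of arcs.

\begin{claim}\label{claim:runs}
At most $C_3$ positive runs contain a marked vertex.
\end{claim}

\noindent
At most $\ell$ axes pass through a given vertex. So the axes which contain a marked vertex fall into at most $3n\ell$ orbits under $H$. Each of them contains at most $3n\ell$ marked vertices. Otherwise, two of these vertices would be related both by an element of $H$ and by a nontrivial power of the corresponding conjugate of $a$. As $P$ acts freely on $T$, this contradicts the choice of $a$.

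Now consider an endpoint of a run on such an axis $l$. It is an endpoint of $I$, a branch point of $Y$, or an endpoint of $l\cap Y$. Therefore the runs on the axes of one $H$-orbit have at most $(3n\ell+2)^2$ possible lengths. The claim follows, since the positive runs have distinct lengths.

\begin{claim}\label{claim:arc}
There is an edge $E$ of $\Theta$ which is crossed exactly once by the projection of $I$, and whose label has length at least $L/(10n)$ in $X$.
\end{claim}

\noindent
The graph $\Theta$ has at most $8n$ oriented edges. By Claim~\ref{claim:runs}, there is one, say $E$, whose lifts in the oriented segment $I$ contain at least $(b-C_3)/(8n)$ positive runs in their interiors. A run in the interior of one lift gives a run of the same length in every other lift contained in $I$. Since the positive runs have distinct lengths, $I$ contains only one lift of $E$ with the given orientation. This lift contains two runs $I_l^+,I_{l'}^+$ with
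$$l'-l\ge\frac{b-C_3}{8n}-1>0.$$
A lift of $E$ with the opposite orientation would contain a negative run with the length of $I_{l'}^+$, followed by a negative run with the length of $I_l^+$. These could only be $I_{l'+1}^-$ and $I_{l+1}^-$, which do not appear in this order. So $E$ is crossed exactly once.

The lift of $E$ meets $g_lT_j$ and $g_{l'}T_j$, which $\iota$ sends within bounded distance of $g_l$ and $g_{l'}$. As $p$ is geodesic, $d_X(g_l,g_{l'})\ge l'-l$. By alignment, the label of $E$ has length at least $l'-l-C_4$. This is at least $L/(10n)$, because $b\ge0.99L$ and $L$ is large.

\medskip\noindent
\textbf{Replacing the arc.} Let $\eta$ be the path in $\Theta$ which is the projection of $I$. Its label is $\iota(y_-)^{-1}\iota(y_+)$. Attach to $\Theta$ a new edge $E'$, from the end of $\eta$ to its origin, with label
$$\big(\iota(y_+)^{-1}g_bs_bv_b\big)\cdot\big(w_bv_{b+1}\cdots v_Lw_L\big)\cdot\big((g_1s_1)^{-1}\iota(y_-)\big).$$
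By \eqref{eq:congruence}, the label of the loop $\eta E'$ belongs to $N$. The first and last factors have bounded length in $X$, because $y_+\in g_bT_j$ and $y_-\in g_1T_j$. By the choice of $\varepsilon$, the label of $E'$ therefore has length at most
$$C_5+(L-b+1)(1+|w|_X+|z|_X)\le C_5+\frac{L}{50n}.$$
Let $\Theta'$ be obtained from $\Theta\cup E'$ by removing $E$. The loop $\eta E'$ crosses each of $E$ and $E'$ once. So the complex obtained by attaching a disc along this loop collapses onto both $\Theta$ and $\Theta'$. This gives an isomorphism $\pi_1(\Theta)\to\pi_1(\Theta')$ which preserves the labels of loops modulo $N$. Identifying $\pi_1(\Theta)$ with $H$, we obtain a homomorphism $\beta:H\to\Gamma$ with $\beta(h)\in hN$ for all $h$, whose image is carried by $\Theta'$. It takes its values in $P$ because $N\le P$. The graph $\Theta'$ has at most $4n$ edges, so Lemma~\ref{lemma:volume} and Claim~\ref{claim:arc} give
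$$\vol(\beta(H))\le\vol(H)+C_1-\frac{L}{10n}+C_5+\frac{L}{50n}<\vol(H).\qedhere$$
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Proposition~\ref{prop:simple}, the group $S$ is infinite and simple, and the $M_j$ are $m$ distinct characteristic subgroups of $\FF_n$ with quotient $S$.

Let $t\le n$, and let $\alpha:\FF_t\to S$ be a homomorphism. Among its lifts $\tilde\alpha:\FF_t\to P$, choose one whose image $H$ has minimal volume. The group $H$ is free, as it acts freely on $T$. By Proposition~\ref{prop:surgery}, one of the following holds.
\begin{enumerate}
\item One has $H\cap N=\{1\}$. Then the image of $\alpha$ is free. In particular $\alpha$ is not onto.
\item One has $H=\gamma F_j\gamma^{-1}$ for some $j$ and some $\gamma\in\Gamma$. Then $t=n$ and $\alpha$ is onto.
\end{enumerate}
This shows that $d(S)=n$, and that every proper subgroup of $S$ generated by at most $n$ elements is free.

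Finally, let $\alpha:\FF_n\to S$ be onto. We are in the second case. The map $g\mapsto\gamma^{-1}\tilde\alpha(g)\gamma$ is an epimorphism $\FF_n\to F_j$, hence an isomorphism since $\FF_n$ is Hopfian. As $N$ is normal in $\Gamma$, it sends $\ker\alpha$ to $N\cap F_j$. So $\ker\alpha$ is the image of $M_j$ under an automorphism of $\FF_n$. Since $M_j$ is characteristic, $\ker\alpha=M_j$.
\end{proof}

\addcontentsline{toc}{section}{References}

{\footnotesize
\begin{thebibliography}{DGO17}

\bibitem[AO96]{AO} G.~Arzhantseva and A.~Olshanskii. The class of groups all of whose subgroups with lesser number of generators are free is generic. \emph{Math. Notes}, 59:350--355, 1996.

\bibitem[BFH97]{BFH} M.~Bestvina, M.~Feighn, and M.~Handel. Laminations, trees, and irreducible automorphisms of free groups. \emph{Geom. Funct. Anal.}, 7:215--244, 1997.

\bibitem[CF23]{CFF} R.~Coulon and F.~Fournier-Facio. Infinite simple characteristic quotients. Preprint, 2023.

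\bibitem[DGO17]{DGO} F.~Dahmani, V.~Guirardel, and D.~Osin. Hyperbolically embedded subgroups and rotating families in groups acting on hyperbolic spaces. \emph{Mem. Amer. Math. Soc.}, 245(1156), 2017.

\bibitem[GH21]{GH} A.~Genevois and C.~Horbez. Acylindrical hyperbolicity of automorphism groups of infinitely ended groups. \emph{J. Topol.}, 14:963--991, 2021.

\bibitem[Gub86]{Guba} V.~Guba. A finitely generated simple group with free 2-generated subgroups. \emph{Sibirsk. Mat. Zh.}, 27(5):50--67, 1986.

\bibitem[Hal36]{Hall} P.~Hall. The Eulerian functions of a group. \emph{Quart. J. Math.}, 7:134--151, 1936.

\bibitem[Hul16]{Hull} M.~Hull. Small cancellation in acylindrically hyperbolic groups. \emph{Groups Geom. Dyn.}, 10:1077--1119, 2016.

\bibitem[KR14]{KR} I.~Kapovich and K.~Rafi. On hyperbolicity of free splitting and free factor complexes. \emph{Groups Geom. Dyn.}, 8:391--414, 2014.

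\bibitem[KS05]{KS} I.~Kapovich and P.~Schupp. Genericity, the Arzhantseva--Ol'shanskii method and the isomorphism problem for one-relator groups. \emph{Math. Ann.}, 331:1--19, 2005.

\bibitem[KSS06]{KSS} I.~Kapovich, P.~Schupp, and V.~Shpilrain. Generic properties of Whitehead's algorithm and isomorphism rigidity of random one-relator groups. \emph{Pacific J. Math.}, 223:113--140, 2006.

\bibitem[Kou]{Kou} E.~Khukhro and V.~Mazurov, editors. \emph{Unsolved problems in group theory. The Kourovka notebook}. arXiv:1401.0300.

\bibitem[LS77]{LS} R.~Lyndon and P.~Schupp. \emph{Combinatorial group theory}. Springer, 1977.

\bibitem[Ols93]{Ols} A.~Olshanskii. On residualing homomorphisms and $G$-subgroups of hyperbolic groups. \emph{Internat. J. Algebra Comput.}, 3:365--409, 1993.

\bibitem[Osi10]{Osin} D.~Osin. Small cancellations over relatively hyperbolic groups and embedding theorems. \emph{Ann. of Math. (2)}, 172:1--39, 2010.

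\bibitem[Sta99]{Sta} J.~Stallings. Whitehead graphs on handlebodies. In \emph{Geometric group theory down under}, pages 317--330. de Gruyter, 1999.

\bibitem[Wie88]{Wie} J.~Wiegold. Is the direct square of every 2-generator simple group 2-generator? \emph{Publ. Math. Debrecen}, 35:207--209, 1988.

\bibitem[WW78]{WW} J.~Wiegold and J.~S. Wilson. Growth sequences of finitely generated groups. \emph{Arch. Math. (Basel)}, 30:337--343, 1978.

\end{thebibliography}}

\end{document}
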